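\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\cN}{{\cal N}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cE}{{\cal E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The Sea-Boson Vacuum as the Ground State of the Dense Electron Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Sea-displacement operators are not canonical bosons. We prove that
the wave function obtained by treating them as such is nevertheless the true
ground state of the spinless three-dimensional electron gas in the mean-field
regime, up to an error $O(k_F^{-1/6+\nu})$ in norm, for every $\nu>0$. The
Coulomb potential is allowed, with any coupling constant. The ground state is
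unique, it is separated from the excited states by a gap that does not close,
and its energy is found with an error $O(k_F^{-1/3+\nu})$, in place of the
known $O(k_F^{5/6+\nu})$. The joint characteristic function of all the
occupation numbers is shown to be asymptotically a bosonic determinant. The
weight of the filled Fermi sea in the ground state tends to a nonzero limit,
which is calculated in terms of the phase of the dielectric function.
\end{abstract}

\section{Introduction}

The purpose of this article is to show that the sea-boson method gives the
correct many-body wave function in a definite limit, and to bound its error.
The method \cite{Sawada,Chang} regards the operators that move a fermion across
the Fermi surface as bosons. Setlur and Citrin \cite{SC} defined these
sea-displacement operators in terms of the Fermi fields and showed that they
obey Bose commutation rules within the random-phase approximation (RPA). They
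also concluded that this approximation is uncontrolled, since one does not know
in advance whether the interacting state lies where the rules apply. A later,
nonlocal definition represents the Fermi bilinears exactly, but the resulting
operators are not bosons either \cite{KJS}.

There is by now a rigorous theory for $N$ fermions on a fixed torus with
coupling proportional to $1/k_F$. This mean-field regime describes a dense gas
in a box whose side is a fixed, arbitrary number of screening lengths.
Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS} derived the RPA
correlation energy for weak smooth potentials. Larger potentials were treated
in \cite{BPSS,CHN1}, and the Coulomb potential by Christiansen, Hainzl and Nam
\cite{CHN2,CHN3}. These results do not identify the ground state. As Benedikter
and Lill \cite{BL} point out, one additional particle-hole pair may cost an
energy of order one, which is far below the accuracy of the energy estimates.
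The momentum distributions in \cite{BL,BLN,OY} accordingly belong to trial
states.

Here we identify the ground state itself. We write the hamiltonian as a
constant plus a sum of squares, with a remainder that is smaller than the cost
of one pair. The squares nearly annihilate a Gaussian in the sea-displacement
operators, and we show that every vector they nearly annihilate is close to a
multiple of that Gaussian. It then becomes possible to compute quantities that
one extra pair would change completely, such as the overlap with the Fermi sea.
The results are stated in Sections 3 and 4, and the longer estimates are in the
appendices.

\section{Canonical Sea-Bosons}

We first fix the notation and solve the problem for exact bosons, since this
tells us which squares to write down for fermions. Momenta belong to
$\mathbb Z^3$. We write $K=k_F$, and the number of particles $N$ is the number
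of lattice points with $|x|\le K$. The hamiltonian, on the $N$-particle space,
is
\begin{equation}
H=\sum_x|x|^2c_x^\dagger c_x+\frac12\sum_{q\ne0}w_q\sum_{x,y}
c^\dagger_{x+q}c^\dagger_{y-q}c_yc_x ,\qquad w_q=\frac{v_q}{K},\quad w_0=0 .
\label{HAM}
\end{equation}
We assume that $v_q$ is a nonincreasing function of $|q|$, independent of $K$,
and that $0\le v_q\le g/|q|^2$ for some $g$, which need not be small. Constants
$C,c>0$ depend only on $g$, and $K$ is always sufficiently large. The notation
$X\lesssim Y$ means that $X\le C_\nu K^\nu Y$ for every $\nu>0$. For operators
we put $|O|^2=O^\dagger O$ and $\av O_\psi=\av{\psi,O\psi}$.

The filled Fermi sea is $\Omega$, and $E_{FS}=\av H_\Omega$. The letter $p$
always denotes a momentum with $|p|>K$, and $h$ one with $|h|\le K$. A pair
$\alpha=(p,h)$ has momentum $q_\alpha=p-h$, energy
$\lambda_\alpha=|p|^2-|h|^2\ge1$ and mirror image $\bar\alpha=(-p,-h)$. Its
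sea-displacement operator is
\begin{equation}
A_\alpha=c_h^\dagger c_p .
\end{equation}
This is the RPA form of the operator of \cite{SC}. No approximate commutation
rule will be assumed for it. Let $L_q$ be the set of pairs of momentum $q$. It
is known (\cite{CHN1}, Appendix A) that for all $q\neq0$
\begin{equation}
\sum_{\alpha\in L_q}\frac1{\lambda_\alpha}\le CK,\qquad
|L_q|\le CK^2\min(|q|,K),\qquad\mbox{and hence}\qquad
\sum_\alpha\frac{w_{q_\alpha}^2}{\lambda_\alpha}\le\frac CK .
\label{LUNE}
\end{equation}
The RPA dielectric function is
\begin{equation}
\epsilon_q(\omega)=1+2w_q\sum_{\alpha\in L_q}
\frac{\lambda_\alpha}{\lambda_\alpha^2-\omega^2}.
\end{equation}
For real $t$ it obeys $1\le\epsilon_q(it)\le\epsilon_q(0)\le1+C|q|^{-2}$.

On $\ell^2(L_q)$ let $\lambda$ be the diagonal matrix of pair energies and
${\bf1}$ the vector with all entries equal to one. As in \cite{CHN1,CHN2},
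define
\begin{equation}
F=\big(\lambda^2+2w_q\lambda^{1/2}{\bf1}{\bf1}^t\lambda^{1/2}\big)^{1/2},\qquad
U=\lambda^{-1/2}F\lambda^{-1/2}=1+2G .
\end{equation}
Then
\begin{equation}
U\lambda U=\lambda+2w_q{\bf1}{\bf1}^t .
\label{RIC}
\end{equation}
Inserting the resolvent formula for a perturbation of rank one into
$F=\frac2\pi\int_0^\infty[1-t^2(F^2+t^2)^{-1}]dt$ gives
\begin{equation}
G_{\alpha\beta}=\frac{2w_q}\pi\int_0^\infty
\frac{t^2\,dt}{\epsilon_q(it)(\lambda_\alpha^2+t^2)(\lambda_\beta^2+t^2)},
\qquad
\frac1{\epsilon_q(0)}\frac{w_q}{\lambda_\alpha+\lambda_\beta}
\le G_{\alpha\beta}\le\frac{w_q}{\lambda_\alpha+\lambda_\beta}.
\label{GB}
\end{equation}
Thus $G=G_q$ is a positive semidefinite matrix, with $\tr G_q\le C|q|^{-2}$. We
also write $G$ for the direct sum of the $G_q$. It commutes with the reflection
$J:\alpha\mapsto\bar\alpha$. Put
\begin{equation}
R=G(1+G)^{-1},\qquad T=-RJ .
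\end{equation}
Since $0\le R\le G$ and $\|G\|\le C$, there is a constant $\theta\in(0,1)$ such
that
\begin{equation}
\|R\|\le\theta,\qquad R_{\alpha\alpha}\le\frac{w_{q_\alpha}}{2\lambda_\alpha},
\qquad\tr R_q^2\le C|q|^{-4}.
\label{RB}
\end{equation}

If $b_\alpha$ are canonical bosons, Eq.~(\ref{RIC}) gives
\[
\sum_\alpha\lambda_\alpha b^\dagger_\alpha b_\alpha+\frac12\sum_qw_q
\no{\Big|\sum_{\alpha\in L_q}(b_\alpha+b^\dagger_{\bar\alpha})\Big|^2}
=E_{ring}+\sum_\alpha\lambda_\alpha
\Big|b_\alpha+\sum_\beta G_{\alpha\beta}(b_\beta+b^\dagger_{\bar\beta})\Big|^2 .
\]
All the squares annihilate $\exp(\frac12b^\dagger Tb^\dagger)|0\rangle$, because
$T+GT+GJ=0$. The constant is
\begin{equation}
E_{ring}=-\tr G\lambda G=\frac1{2\pi}\sum_{q\ne0}\int_0^\infty
\big[\log\epsilon_q(it)-\epsilon_q(it)+1\big]dt .
\label{RING}
\end{equation}
To get the last form, use
$\tr G_q\lambda G_q=\frac12w_q|L_q|-\tr\lambda G_q$, which is the trace of
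Eq.~(\ref{RIC}), and integrate by parts in Eq.~(\ref{GB}). By
Eqs.~(\ref{LUNE}) and (\ref{GB}),
$|E_{ring}|\le CK\sum_qw_q^2|L_q|\lesssim K$. For fermions there is also the
second-order exchange energy \cite{GMB,CHN2},
\begin{equation}
E_{ex}=\frac12\sum_{p+p'=h+h'}
\frac{w_{p-h}\,w_{p-h'}}{\lambda_{ph}+\lambda_{p'h'}} .
\end{equation}

\section{The Nature of the Ground State}

We now replace the bosons in the Gaussian by sea-displacement operators. For a
symmetric matrix $M$ write
$\cT[M]=\frac12\sum M_{\alpha\beta}A^\dagger_\alpha A^\dagger_\beta$. The
\emph{sea-boson vacuum} is the $N$-fermion state
\begin{equation}
\Phi=\sum_{n=0}^{n_0}\Phi_n,\qquad\Phi_n=\frac{\cT[T]^n}{n!}\,\Omega,\qquad
n_0=\lceil\log^2K\rceil .
\end{equation}
Put $E_*=E_{FS}+E_{ring}+E_{ex}$, and let $E_0\le E_1$ be the two lowest
eigenvalues of $H$, counted with multiplicity.

\medskip\noindent{\bf Theorem 1.} {\it For all sufficiently large $K$ we have
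$E_1-E_0\ge c$. In particular the normalized ground state $\Psi$ is unique up
to a phase. With the phase chosen so that $\av{\Omega,\Psi}\ge0$,}
\begin{equation}
\Big\|\Psi-\frac\Phi{\|\Phi\|}\Big\|\lesssim K^{-1/6},\qquad
|E_0-E_*|\lesssim K^{-1/3}.
\end{equation}

\subsection{Role of the Dressed Fermions}

Let $a_p=c_p$ and $a_h=c_h^\dagger$, so that $a_x\Omega=0$ and
$A_{ph}=a_ha_p$. From now on normal ordering refers to the $a_x$. Put
$e_x=\big||x|^2-\lfloor K^2\rfloor-\frac12\big|\ge\frac12$, so that
$\lambda_{ph}=e_p+e_h$, and
\[
\cN=\sum_xa_x^\dagger a_x,\qquad H_0=\sum_xe_xa^\dagger_xa_x,\qquad
\cM=(\cN+1)(1+H_0/K).
\]
On the $N$-particle space, $\cN$ is twice the number of pairs and $H_0$ is the
kinetic energy measured from that of $\Omega$. We denote by $\psi_m$ the
component of $\psi$ with $\cN=m$. The density operator is
\[
\rho_q=\sum_xc^\dagger_{x-q}c_x=\sum_{\alpha\in L_q}\phi_\alpha+D_q,\qquad
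\phi_\alpha=A_\alpha+A^\dagger_{\bar\alpha}.
\]
Here $D_q=D_{-q}^\dagger$ collects the terms that do not cross the Fermi
surface, and $\|D_q\psi\|\le\|\cN\psi\|$. The RPA discards $D_q$. We keep it
inside the squares for $|q|\le Q$, where $Q=K^{2/3}$. For these $q$ let
$z=w_q\epsilon_q(0)^{-1}U\lambda^{-1}{\bf1}$. Equations (\ref{RIC}) and
(\ref{GB}) give
\begin{equation}
U\lambda z=w_q{\bf1},\qquad
z^t\lambda z=\frac{w_q}2\Big(1-\frac1{\epsilon_q(0)}\Big),\qquad
0\le z_\alpha\le\frac{w_q}{\lambda_\alpha}.
\label{ZB}
\end{equation}
For $|q|>Q$ let $z=0$. Now define
\begin{equation}
Y_\alpha=\sum_\beta G_{\alpha\beta}\phi_\beta+z_\alpha D_{q_\alpha},\qquad
d_p=\sum_ha_h^\dagger Y_{ph},\qquad d_h=-\sum_pa_p^\dagger Y_{ph},
\end{equation}
\begin{equation}
\cS=\sum_xe_x\big(|a_x+d_x|^2+|d_x^\dagger|^2\big)
+\sum_{0<|q|\le Q}\frac{w_q}{2\epsilon_q(0)}|D_q|^2\ \ge0 .
\label{SOS}
\end{equation}
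Completing squares with dressed fermions $a_x+d_x$, with $D_q$ included, is the
idea of \cite{CHN3}. Our dressing is different and leaves no separate bosonic
squares. The terms $|d_x^\dagger|^2$ cancel all products of six Fermi operators
exactly. This device is familiar from the theory of reduced density matrices
\cite{Erdahl,Hastings}.

Theorem 1 rests on four facts. Operator inequalities are meant on the form
domain of $H_0$ in the $N$-particle space.

\medskip\noindent{\bf Fact 1} (Appendix B). {\it $H=E_*+\cS+\cE$, where
$\pm\cE\lesssim K^{-1/3}\cM$.}

\medskip\noindent{\bf Fact 2} (Appendix B). {\it If $H\psi=E\psi$ and
$E\le E_{FS}+1$, then $\av\cM_\psi\lesssim\av{\cN+1}_\psi$.}

\medskip\noindent{\bf Fact 3} (Appendix C). {\it $\cN\le C(1+\cS)$. Moreover
$\|\psi\|^2\le C\av\cS_\psi$ whenever $\av{\Omega,\psi}=0$.}

\medskip\noindent{\bf Fact 4} (Appendix D). {\it $1\le\|\Phi\|\le C$,
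$\av\cM_\Phi\lesssim1$ and $\av\cS_\Phi\lesssim K^{-1/3}$.}

\subsection{Proof of Theorem 1}

Fix $0<\nu<1/3$, put $\xi=K^{-1/3+\nu}$, and let the constants multiplying
$\xi$ depend on $\nu$. Using $\Phi$ as a trial state, Facts 1 and 4 give
$E_0\le E_*+C\xi$. Let $\psi$ be a normalized eigenvector with eigenvalue
$E\le E_0+1$. Since $E_0\le E_{FS}$, Facts 1, 2 and 3 give
\[
\av\cS_\psi\le E-E_*+C\xi\av{\cN+1}_\psi\le E-E_*+C\xi\big(1+\av\cS_\psi\big).
\]
For large $K$ we conclude that
\begin{equation}
0\le\av\cS_\psi\le2(E-E_*)+C\xi\le2(E-E_0)+C\xi .
\label{SB}
\end{equation}
The choice $E=E_0$ proves the energy estimate.

Suppose that $E_1\le E_0+1$. The span of two orthonormal eigenvectors belonging
to $E_0$ and $E_1$ contains a unit vector orthogonal to $\Omega$. Since
$\psi\mapsto\av\cS_\psi^{1/2}$ is a seminorm, Fact 3 and Eq.~(\ref{SB}) give
$1\le C(E_1-E_0)+C\xi$. This proves the gap.

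Finally put $s=\av{\Omega,\Psi}\in[0,1]$. The vector $\Psi-s\Phi$ is orthogonal
to $\Omega$, so that
\[
\|\Psi-s\Phi\|^2\le C\big(\av\cS_\Psi+\av\cS_\Phi\big)\le C\xi .
\]
It follows that $s\|\Phi\|=1+O(\xi^{1/2})$, and the proof is complete.

\subsection{Comparison With Other Rigorous Results}

For the Coulomb potential, the bounds previously known were
\[
-C_\nu K^{5/6+\nu}\le E_0-E_*\le C\sqrt{\log K},
\]
from \cite{CHN3} and \cite{CHN2} respectively. Theorem 1 covers the class of
potentials of \cite{CHN3} and makes both errors tend to zero. We use the lower
bound of \cite{CHN3} once, as a rough estimate of the kinetic energy in the
proof of Fact 2. Approximations in norm were known for the time evolution of
specially prepared fermionic states \cite{DYN} and for the ground state of the
mean-field Bose gas \cite{LNSS}. We know of none for the ground state of
Eq.~(\ref{HAM}), even with a smooth potential.

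The correlation energy in the thermodynamic limit is the subject of the recent
preprints \cite{BLPS,TL}. That limit is not covered here, since our proof uses
the spacing of the kinetic energy levels on the fixed torus. We also do not
treat the one-dimensional and electron-hole systems discussed in \cite{SC}.

\section{Occupation Numbers and the Weight of the Fermi Sea}

In \cite{SC} the correlations of the occupation numbers $n_x=c_x^\dagger c_x$
had to be supplied by an ansatz. We can now compute their joint characteristic
function in the true ground state. Let $n_F$ be the indicator of the Fermi
ball. For a real function $\varphi$ on $\mathbb Z^3$ put
\[
{\cal U}_\varphi=\exp\Big(i\sum_x\varphi_x[n_x-n_F(x)]\Big),\qquad
(T_\varphi)_{\alpha\beta}=e^{i\varphi_\alpha}T_{\alpha\beta}e^{i\varphi_\beta},
\qquad\varphi_{(p,h)}=\varphi_p-\varphi_h .
\]
Powers of determinants are defined by the series for $\tr\log$. We also need
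the limiting dielectric function and its phase,
\[
\epsilon_q^\infty(u)=1+2\pi v_q\int_0^1\frac{s^2\,ds}{s^2-u^2},\qquad
\delta_q(u)=\arg\epsilon^\infty_q(u+i0)\in[0,\pi]\quad(u>0).
\]
The phase lies between $0$ and $\pi$ on the particle-hole continuum $u<1$. It
equals $\pi$ from $u=1$ up to the collective mode and vanishes beyond it.

\medskip\noindent{\bf Theorem 2.} {\it Uniformly in $\varphi$,
\begin{equation}
\left|\av{{\cal U}_\varphi}_\Psi-
\frac{\det(1-T^2)^{1/2}}{\det(1-TT_\varphi)^{1/2}}\right|\lesssim K^{-1/6}.
\label{CHAR}
\end{equation}
Furthermore,
\begin{equation}
\lim_{K\to\infty}|\av{\Omega,\Psi}|^2=\exp\left(-\frac1{2\pi^2}\sum_{q\ne0}
\int_0^\infty\!\!\int_0^\infty\frac{\delta_q(u)\,\delta_q(u')}{(u+u')^2}
\,du\,du'\right).
\label{WEIGHT}
\end{equation}
This limit is strictly between $0$ and $1$ unless $v$ vanishes identically.}

\medskip
For example, let $\varphi$ be equal to $t$ outside the Fermi ball and to zero
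inside. Then $T_\varphi=e^{2it}T$, and Eq.~(\ref{CHAR}) gives the distribution
of the number of pairs.

Let us prove the theorem. In Appendix D it is shown that, uniformly in
$\varphi$,
\begin{equation}
\big|\av{{\cal U}_\varphi}_\Phi-\det(1-TT_\varphi)^{-1/2}\big|
\lesssim K^{-1/2}.
\label{DET}
\end{equation}
With Theorem 1 this gives Eq.~(\ref{CHAR}). Taking $\varphi=0$ also gives
\begin{equation}
|\av{\Omega,\Psi}|^2=\prod_{q\ne0}\det(1-R_q^2)^{1/2}+o(1).
\label{PROD}
\end{equation}
By Eq.~(\ref{RB}) we have $0\le-\log\det(1-R_q^2)\le C|q|^{-4}$. The product is
therefore bounded away from zero, and it suffices to find the limit of each
factor with $v_q>0$.

We use Cauchy determinants, as in Anderson's treatment of an impurity in a
Fermi gas \cite{Anderson}. Let $\lambda_1<\dots<\lambda_n$ be the distinct pair
energies in $L_q$. The positive zeros of $\epsilon_q$ interlace with them,
$\lambda_1<\omega_1<\dots<\lambda_n<\omega_n$, and
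\begin{equation}
\epsilon_q(\omega)=\prod_i\frac{\omega_i^2-\omega^2}{\lambda_i^2-\omega^2}.
\label{ZEROS}
\end{equation}
We may restrict all matrices to the $n$-dimensional space of vectors that
depend on $\alpha$ only through $\lambda_\alpha$, since $R_q=0$ on its
orthogonal complement. There $1-R_q^2=4U(1+U)^{-2}$, so that
\[
\det(1-R_q^2)=4^n\det F\,\det\lambda\,/\det(F+\lambda)^2 .
\]
The eigenvalues of $F$ are the $\omega_j$. Its matrix of eigenvectors is
$O_{ij}=s_i/(\omega_j^2-\lambda_i^2)$, where $s_i>0$ are the components of
$\lambda^{1/2}{\bf1}$. The matrix $(F+\lambda)O$ has entries
$s_i/(\omega_j-\lambda_i)$. The ratio of these two Cauchy determinants is
\[
\det(F+\lambda)=\frac{\prod_{i,j}(\omega_i+\lambda_j)}
{\prod_{i<j}(\omega_i+\omega_j)(\lambda_i+\lambda_j)} .
\]
Let $m_K$ be the measure $du/u$ restricted to the set where $2K|q|u$ lies in
one of the intervals $(\lambda_i,\omega_i)$. We have obtained
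\begin{equation}
\log\det(1-R_q^2)=\sum_{i,j}\log
\frac{(\omega_i+\omega_j)(\lambda_i+\lambda_j)}
{(\omega_i+\lambda_j)(\lambda_i+\omega_j)}
=-\iint\frac{uu'}{(u+u')^2}\,dm_K(u)\,dm_K(u').
\label{CAUCHY}
\end{equation}
From Eq.~(\ref{ZEROS}) we also have
\begin{equation}
\int\frac{u^2}{u^2+\tau^2}\,dm_K(u)=\frac12\log\epsilon_q(2iK|q|\tau),
\qquad\tau\ge0 .
\label{STIEL}
\end{equation}

Now let $K\to\infty$ at fixed $q$, and let $\ell$ be the greatest common
divisor of the components of $q$. The energies $\lambda=2p\cdot q-|q|^2$ lie in
an arithmetic progression of step $2\ell$. Each value selects a plane, which
carries a translate of a fixed planar lattice with cell area $|q|/\ell$. For
$0<\lambda\le2K|q|-|q|^2$, the allowed $p$ in this plane are the lattice points
of an annulus of area $\pi\lambda$. A disc of radius $r$, with any centre,
contains $\pi r^2\ell/|q|+O_q(1+r^{2/3})$ points of the lattice \cite{vdC}. The
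annulus thus contains $\pi\lambda\ell/|q|+O_q(K^{2/3})$ points. The remaining
$O_q(1)$ planes contribute $O_q(1)$ to $\sum1/\lambda_\alpha$. It follows that
the measure with mass $1/(K\lambda_\alpha)$ at each point
$\lambda_\alpha/(2K|q|)$ converges weakly to $\pi\,du$ on $[0,1]$. Hence the
right side of Eq.~(\ref{STIEL}) tends to $\frac12\log\epsilon_q^\infty(i\tau)$
for every $\tau\ge0$.

The $m_K$ have bounded mass. They also have uniformly bounded support, because
$\omega_n^2\le\lambda_n^2\epsilon_q(0)$. Any weak limit point $m$ has total
mass $\frac12\log\epsilon_q^\infty(0)$ and satisfies the limit of
Eq.~(\ref{STIEL}) for $\tau>0$. Letting $\tau\to0$ shows that $m$ has no atom
at the origin. Stieltjes inversion then gives $dm=\delta_q(u)\,du/(\pi u)$;
there is no singular part, since the phase is bounded. The kernel in
Eq.~(\ref{CAUCHY}) is bounded, and it is continuous away from $(0,0)$. We may
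therefore pass to the limit, and Eq.~(\ref{PROD}) becomes Eq.~(\ref{WEIGHT}).

\section{Conclusions}

In the mean-field regime the sea-boson method is a controlled approximation to
the wave function, with $1/k_F$ as the small parameter and with no restriction
on the coupling constant. Although the gas contains of order $k_F^3$ particles,
its ground state has a bounded mean number of pairs. Their statistics are
asymptotically those of a Gaussian state of bosons, and the Fermi sea keeps the
finite weight in Eq.~(\ref{WEIGHT}). We do not claim that the exponents $1/6$
and $1/3$ are optimal.

\section*{Appendix A}

Here we collect some lattice sums and operator estimates. For a nonnegative
even function $\sigma$ on $\mathbb Z^3$ define
\[
\zeta(\sigma)=\sup_x\sum_y\frac{\sigma_{x-y}}{e_y},\qquad
\eta(x)=\sum_{y\ {\rm opposite\ to}\ x}\frac{w_{x-y}}{e_x+e_y}.
\]
Two momenta are called opposite if the Fermi surface separates them. Put
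$\bar w_q=g/(K\max(1,|q|^2))$, and let $w^>$ be the restriction of $w$ to
$|q|>Q$. We claim that
\begin{equation}
\sup_x\eta(x)\le\zeta(\bar w)\le\frac CK,\qquad
\zeta(w^>)\lesssim Q^{-2},\qquad\sum_x\eta(x)^2\lesssim K^{-1}.
\label{LAT}
\end{equation}

A strictly convex plane curve of length $r\ge1$ carries $O(r^{2/3})$ lattice
points \cite{Jarnik}. Slicing by coordinate planes, we see that a sphere has
$O(r^{5/3})$ lattice points in any ball of radius $r$. Each value $j+\frac12$
of $e_y$ occurs on at most two spheres. Treating $j\le r^3$ and $j>r^3$
separately, we get $\sum_{|y-x|\le r}1/e_y\le Cr^{5/3}\log2r$. A sum over
dyadic $r$ proves the first claim.

By the divisor bound for sums of two squares, a sphere $|y|^2=j\le4K^2$ has
$\lesssim K$ lattice points. Hence
\begin{equation}
\sum_{|y|\le2K}1/e_y\lesssim K .
\label{R3}
\end{equation}
We also have $\sum_{|y|>2K,\,y\ne x}|x-y|^{-2}|y|^{-2}\le C/K$. These two
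estimates prove the second claim.

The shell $j\le||y|-K|<j+1$ has $O(\min(r,K+j)^2)$ lattice points in a ball of
radius $r\ge1$. The sum of $|x-y|^{-2}$ over its points $y\ne x$ is thus
$O(\log(K+j))$. For $j\ge1$ we have $e_y\ge cj(K+j)$ on this shell. Summing
over $j$ gives $\eta(x)\lesssim K^{-1}(e_x^{-1}+K^{-1})$. For $|x|>2K$ we have
directly $\eta(x)\le CK^2|x|^{-4}$. The third claim now follows from
Eq.~(\ref{R3}).

Next consider the exchange self-energy $X(x)=\sum_hw_{x-h}$. By monotonicity we
may write $v_q=\sum_{n\ge|q|^2}u_n$, with $u_n\ge0$ and
$\sum_{n\geq j}u_n\le g/j$. Then $\sum_nu_n\min(n,K^2)\le C\log K$. The number
of $h\ne x$ with $|h-x|^2\le n$ differs by $O(\min(n,K^2))$ from the volume of
the intersection of the two balls. That volume is a function of $|x|$ with
Lipschitz constant at most $\pi\min(n,K^2)$. Since $||x|-K|\le2e_x/K$, there is
a number $X_0$ such that
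\begin{equation}
|X(x)-X_0|\lesssim K^{-1}(1+e_x/K).
\label{SELF}
\end{equation}

We turn to operators. For a creation polynomial
$P=\sum f(x_1,\dots,x_k)a^\dagger_{x_1}\cdots a^\dagger_{x_k}$, let $\|P\|_2$
be the $\ell^2$ norm of $f$, which need not be antisymmetric. The
Cauchy--Schwarz inequality, applied to $P^\dagger$, gives
\begin{equation}
\|P\psi\|\le\|P\|_2\,\|(\cN+k)^{k/2}\psi\| .
\label{POLY}
\end{equation}
For $k=1$ the anticommutation rules give $\|P\|=\|P\|_2$. Using this in one of
the two variables, we find for $k=2$
\begin{equation}
\|P\psi\|,\ \|P^\dagger\psi\|\le\|P\|_2\,\|(\cN+2)^{1/2}\psi\| .
\label{PAIR}
\end{equation}

Finally let
\[
\cQ=\sum_{q,x,y}W_q(x,y)\no{(c^\dagger_{x+q}c_x)(c^\dagger_{y-q}c_y)},\qquad
|W_q|\le\sigma_q,
\]
where $q=0$ is allowed. Let $\cQ_j$ be the part in which exactly $j$ of the two
bilinears cross the Fermi surface. In any state $\psi$,
\begin{align}
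|\av{\cQ_0}|&\le CK\zeta(\sigma)\av\cM,\label{Q0}\\
|\av{\cQ_1}|&\le CK\Big(\sum_q\sigma_q^2+K\zeta(\sigma^2)\Big)^{1/2}\av\cM,
\label{Q1}\\
|\av{\cQ_2}|&\le C\Big(K\sum|W|^2/\lambda_\alpha\Big)^{1/2}\av\cM .\label{Q2}
\end{align}
The last sum runs over the terms of $\cQ_2$, and $\alpha$ is the pair in the
first bilinear.

To see this, put
$I_q=\sum_{x,y}\|a_xa_y\psi\|\,\|a_{x\pm q}a_{y\pm q}\psi\|$, summed also over
the four choices of sign. The Cauchy--Schwarz inequality with weights
$e_x/e_{x\pm q}$ gives
\[
\sum_q\sigma_qI_q\le4\zeta(\sigma)\av{\cN H_0}\le4K\zeta(\sigma)\av\cM .
\]
This proves Eq.~(\ref{Q0}). The operators $\cQ_1$ and $\cQ_2$ consist of a
bounded number of sums $\sum_\alpha A^\dagger_\alpha O_\alpha$ and adjoints of
such sums. Since $\sum\lambda_\alpha A_\alpha^\dagger A_\alpha\le\cN H_0$, each
has expectation at most
\[
\big(K\av\cM\big)^{1/2}
\Big(\sum_\alpha\|O_\alpha\psi\|^2/\lambda_\alpha\Big)^{1/2}
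\]
in modulus. In $\cQ_1$ the operator $O_\alpha$ moves one excitation by $\pm q$,
and normal ordering gives $\|O_\alpha\psi\|^2\le\sigma_q^2(\av\cN+I_q)$. With
Eq.~(\ref{LUNE}) this proves Eq.~(\ref{Q1}). In $\cQ_2$ it creates or
annihilates a pair, and Eq.~(\ref{PAIR}) proves Eq.~(\ref{Q2}).

\section*{Appendix B}

In this appendix we prove Facts 1 and 2. Call an operator \emph{negligible} if
its expectation is $\lesssim K^{-1/3}\av\cM$ in modulus. We compute between
finite linear combinations of plane-wave determinants. Only finitely many
normal-ordered monomials contribute to such a matrix element, and the sums that
define their coefficients converge absolutely by the estimates below. At fixed
$K$ both $H$ and $\cM$ are form bounded by $H_0+1$, so the result extends to
the form domain.

Wick's theorem gives
\begin{equation}
H=E_{FS}+H_0+\frac12\sum_qw_q\no{|\rho_q|^2}-\sum_xX(x)\no{n_x} .
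\label{WICK}
\end{equation}
The last term is negligible by Eq.~(\ref{SELF}), because $\sum_x\no{n_x}=0$ on
the $N$-particle space. On the other hand,
\begin{equation}
\sum_xe_x\big(|a_x+d_x|^2+|d_x^\dagger|^2\big)=H_0+
\sum_\alpha\lambda_\alpha(A_\alpha^\dagger Y_\alpha+Y^\dagger_\alpha A_\alpha)
+\sum_xe_x\{d_x^\dagger,d_x\}.
\label{EXPAND}
\end{equation}
The main step is to show that, up to negligible terms,
\begin{equation}
\sum_xe_x\{d_x^\dagger,d_x\}=
\sum_\alpha\lambda_\alpha\no{Y_\alpha^\dagger Y_\alpha}-E_{ring}-E_{ex}.
\label{ANTI}
\end{equation}

Put $\chi_p=d_p$ and $\chi_h=d_h^\dagger$, which does not change the
anticommutators. In both cases
\[
\chi_x=\sum_{y,r,s}t(x,y,r,s)\no{c_yc_r^\dagger c_s},
\]
where $y$ is opposite to $x$ and $s-r=x-y$. By Eqs.~(\ref{GB}) and (\ref{ZB}),
\begin{equation}
|t|\le\frac{w_{x-y}}{e_x+e_y}\ \mbox{ always},\qquad
|t|\le\frac{w_{x-y}}{e_x+e_y+e_r+e_s}\ \mbox{ if $r,s$ are opposite}.
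\label{TB}
\end{equation}
We expand $\{\chi_x^\dagger,\chi_x\}$ by Wick's theorem, with indices $y,r,s$
in $\chi_x^\dagger$ and $y',r',s'$ in $\chi_x$. The terms without contraction
cancel, since $\chi_x$ is odd. In the terms with one contraction the two orders
add up to a Kronecker delta. There are the following possibilities.

\medskip
(a) \emph{The contraction $y=y'$.} After summing with weight $e_x$ this is
exactly $\sum\lambda_\alpha\no{Y^\dagger_\alpha Y_\alpha}$.

\medskip
(b) \emph{The contraction $s=s'$ or $r=r'$.} Up to sign, the monomial that
remains is $\no{(c_y^\dagger c_{y'})(c^\dagger_{r'}c_r)}$ or
$\no{(c_y^\dagger c_{y'})(c^\dagger_sc_{s'})}$. Its coefficient is a sum over
$x$ alone, and is bounded by
\[
\sum_x\frac{w_{x-y}w_{x-y'}}{e_x}\le\frac CK\,\bar w_{y-y'}.
\]
Here we used Eq.~(\ref{LAT}) and the fact that one of $|x-y|$, $|x-y'|$ is at
least $|y-y'|/2$. The first bilinear does not cross the Fermi surface, as $y$
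and $y'$ are both opposite to $x$. With $\sigma=C\bar w/K$, Eqs.~(\ref{Q0}) and
(\ref{Q1}) bound these terms by $CK^{-1/2}\av\cM$.

\medskip
(c) \emph{The contraction $y=s'$, or its adjoint $s=y'$.} The monomial is
$\no{(c_s^\dagger c_r)(c^\dagger_{r'}c_{y'})}$, with $q=s-r=y'-r'$. Its
coefficient is again a sum over $x$ alone, bounded by $w_q\eta(y')$. The parts
$\cQ_0$ and $\cQ_1$ are estimated as in (b). For $\cQ_2$, Eqs.~(\ref{LUNE}) and
(\ref{LAT}) give
\[
\sum\frac{|W|^2}{\lambda_\alpha}\le
C\sum_\alpha\frac{w_{q_\alpha}^2}{\lambda_\alpha}\sum_{y'}\eta(y')^2
\lesssim K^{-2}.
\]
By Eq.~(\ref{Q2}) this part is $\lesssim K^{-1/2}\av\cM$.

\medskip
(d) \emph{Two contractions.} By momentum conservation the result is a
combination of the $a_u^\dagger a_u$. Since $2|tt'|\le t^2+t'^2$, it suffices
to bound the sum of $e_xt^2$ over the contributing terms, with the uncontracted
index fixed at $u$. If that index is $r$ or $s$, the sum runs over $x,y$ and is
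at most $\sum_\alpha w_{q_\alpha}^2/\lambda_\alpha\le C/K$. If it is $y$, then
$r$ and $s$ are both contracted. In terms of the $a$'s they are then both
annihilators or both creators, and so they are opposite. Equation (\ref{TB})
gives $e_xt^2\le w_{s-r}^2/(e_r+e_s)$, whose sum over $r,s$ is again at most
$C/K$. These terms are thus bounded by $C\av\cN/K$.

\medskip
(e) \emph{Three contractions.} As $d_x^\dagger\Omega=0$, they give the number
$\sum e_x\|d_x\Omega\|^2$. With $\Gamma=GJ$ and
$\Lambda=\lambda_{ph}+\lambda_{p'h'}$ it equals
\[
\sum\lambda_{ph}\Gamma_{ph,p'h'}\big(\Gamma_{ph,p'h'}-\Gamma_{ph',p'h}\big)
=-E_{ring}-\frac12\sum\Lambda\,\Gamma_{ph,p'h'}\Gamma_{ph',p'h}.
\]
We compare the last sum with $E_{ex}$, using both bounds in Eq.~(\ref{GB}), the
estimate $1-1/\epsilon_q(0)\le C|q|^{-2}$ and the symmetry
$h\leftrightarrow h'$. The difference is at most
\[
C\sum_q\frac{w_q}{|q|^2}\sum_{(p,h)\in L_q}\eta(p)\le
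C\sum_q\frac{w_q|L_q|^{1/2}}{|q|^2}\Big(\sum_x\eta(x)^2\Big)^{1/2}
\lesssim K^{-1/2}.
\]

This proves Eq.~(\ref{ANTI}). What remains is algebra inside the normal
ordering sign, where bilinears commute. The product $A_\alpha^\dagger Y_\alpha$
is already normal ordered, and $Y_\alpha^\dagger=Y_{\bar\alpha}$. Therefore
\[
\sum_\alpha\lambda_\alpha\no{A^\dagger_\alpha Y_\alpha+Y_\alpha^\dagger A_\alpha
+Y_\alpha^\dagger Y_\alpha}
=\sum_\alpha\lambda_\alpha
\no{|Y_\alpha+\tfrac12\phi_\alpha|^2-|\tfrac12\phi_\alpha|^2}.
\]
On $L_q$ we have $Y+\frac12\phi=\frac12U\phi+zD_q$. By Eqs.~(\ref{RIC}) and
(\ref{ZB}), the right side is
\begin{equation}
\frac12\sum_{|q|\le Q}w_q\no{|\rho_q|^2-\frac{|D_q|^2}{\epsilon_q(0)}}
+\frac12\sum_{|q|>Q}w_q\no{|\rho_q-D_q|^2}.
\label{ALG}
\end{equation}
Now $0\le|D_q|^2-\no{|D_q|^2}\le\cN$. The last sum in Eq.~(\ref{SOS}) thus
cancels the term containing $\epsilon_q(0)$, up to $C(Q/K)\cN$, which is
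negligible. Restoring $D_q$ for $|q|>Q$ adds operators of the types $\cQ_0$ and
$\cQ_1$ with $\sigma=w^>$. The factors multiplying $\av\cM$ in Eqs.~(\ref{Q0})
and (\ref{Q1}) are then
\[
\lesssim KQ^{-2}=K^{-1/3}\qquad\mbox{and}\qquad
\lesssim(Q^{-1}+K^2Q^{-4})^{1/2}\le2K^{-1/3}.
\]
Equations (\ref{WICK}), (\ref{EXPAND}), (\ref{ANTI}) and (\ref{ALG}) together
prove Fact 1.

For Fact 2 we use Theorem 1.2 of \cite{CHN3}, with $\beta=1$ and
$\hat V_q=(2\pi)^3v_q$. For every potential in our class it states that
\[
H\ge E_{FS}+E_{ring}+E_{ex}-C_\nu K^{-1/6+\nu}(H_0+K).
\]
We apply it to the potential $2v$, for which $H-E_{FS}$ is replaced by
$2(H-E_{FS})-H_0$. Since $E_{ex}\ge0$ and $|E_{ring}|\lesssim K$, we obtain
\begin{equation}
H_0\le4(H-E_{FS})+C_\nu K^{1+\nu}.
\label{APRIORI}
\end{equation}
If $\psi$ is normalized and is as in Fact 2, then $\av{H_0}_\psi\lesssim K$.
The factor $\cN+1$ is inserted by a double commutator, as in \cite{CHN1}. With
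$f=(\cN+1)^{1/2}$ the eigenvalue equation gives
\[
\av{H-E}_{f\psi}=-\frac12\sum_{m,n}\big(\sqrt{m+1}-\sqrt{n+1}\big)^2
\av{\psi_m,H\psi_n}.
\]
Only $|m-n|=2,4$ contribute, and there the square is at most $C/(m+n+1)$. The
terms of Eq.~(\ref{WICK}) that change $\cN$ are of the types $\cQ_1$ and
$\cQ_2$, with $\sigma=w$. Equations (\ref{Q1}) and (\ref{Q2}), with
polarization, give
$|\av{\psi_m,H\psi_n}|\lesssim K(\av\cM_{\psi_m}+\av\cM_{\psi_n})$ for
$m\ne n$. Hence $\av{H-E}_{f\psi}\lesssim\av{K+H_0}_\psi\lesssim K$. Applying
Eq.~(\ref{APRIORI}) to $f\psi$, we find
$\av{(\cN+1)H_0}_\psi\lesssim K\av{\cN+1}_\psi$. This is Fact 2.

\section*{Appendix C}

Here we prove Fact 3. The starting point is the identity
\[
\sum_xa_x^\dagger(a_x+d_x)=\cN+2{\cal G}+4\cT[GJ]+2{\cal Z},\qquad
{\cal G}=\sum G_{\alpha\beta}A^\dagger_\alpha A_\beta,\qquad
{\cal Z}=\sum z_\alpha A_\alpha^\dagger D_{q_\alpha}.
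\]
The operator ${\cal G}$ is nonnegative and commutes with $\cN$. By
Eqs.~(\ref{ZB}) and (\ref{LUNE}),
\[
|\av{\psi',{\cal Z}\psi}|\le
\Big(CK\sum_\alpha\frac{w_{q_\alpha}}{\lambda_\alpha}
\|A_\alpha\psi'\|^2\Big)^{1/2}
\Big(\sum_{|q|\le Q}w_q\|D_q\psi\|^2\Big)^{1/2}.
\]
The first sum is at most
$\sum_p\eta(p)\|a_p\psi'\|^2\le C\av\cN_{\psi'}/K$, and the second is at most
$C\av\cS_\psi$. Also $\sum\|(a_x+d_x)\psi\|^2\le2\av\cS_\psi$. Consequently
\begin{equation}
\big|\av{\psi',(\cN+2{\cal G}+4\cT[GJ])\psi}\big|\le
C\av\cN_{\psi'}^{1/2}\av\cS_\psi^{1/2}.
\label{TRI}
\end{equation}

We need one more estimate, which is due to \cite{CHN2}:
\begin{equation}
|\av{\cT[M]}_\psi|\le C\|M\|_{HS}\av{\cN+1}_\psi .
\label{HS}
\end{equation}
For completeness, write $\cT[M]=\frac12\sum_pa_p^\dagger P_p$, where the $P_p$
are cubic creation polynomials with $\sum\|P_p\|_2^2=\|M\|_{HS}^2$. In the Wick
expansion of $\{P_p^\dagger,P_p\}$ every term has at least one contraction, so
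that at most two creators and two annihilators remain. Equation (\ref{PAIR})
and the Cauchy--Schwarz inequality in the contracted indices give
$P_p^\dagger P_p\le\{P_p^\dagger,P_p\}\le C\|P_p\|_2^2(\cN+1)$. Summing over
$p$, again by Cauchy--Schwarz, proves Eq.~(\ref{HS}).

Take $\psi'=\psi$ in Eq.~(\ref{TRI}). The blocks of $G$ with $|q|>q_0$ have
total Hilbert--Schmidt norm at most $Cq_0^{-1/2}$. We fix the constant $q_0$ so
that their contribution to ${\rm Re}\av{2{\cal G}+4\cT[GJ]}_\psi$ is at least
$-\frac12\av{\cN+1}_\psi$. For $|q|\le q_0$ write $G_q=\sum_jg_jf_jf_j^t$, with
$g_j\ge0$ and $f_j$ real and orthonormal, and put
$A(f)=\sum f_\alpha A_\alpha$. Distinct pairs in $L_q$ have no momentum in
common, so $[A(f),A(f)^\dagger]\le\|f\|^2$ for $f\in\ell^2(L_q)$. The
contribution of $f=f_j$ is $g_j$ times
\begin{align*}
2\|A(f)\psi\|^2+2\,{\rm Re}\av{A(f)\psi,A(Jf)^\dagger\psi}
&\ge\|A(f)\psi\|^2-\|A(Jf)^\dagger\psi\|^2\\
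&\ge\|A(f)\psi\|^2-\|A(Jf)\psi\|^2-\|\psi\|^2 .
\end{align*}
The first two terms cancel between $q$ and $-q$. These blocks therefore
contribute at least $-\sum_{|q|\le q_0}\tr G_q\,\|\psi\|^2\ge-C\|\psi\|^2$. We
arrive at
\[
\tfrac12\av\cN_\psi\le C\|\psi\|^2+C\av\cN_\psi^{1/2}\av\cS_\psi^{1/2},
\]
which proves $\cN\le C(1+\cS)$.

Now take $\psi'=\psi_m$ in Eq.~(\ref{TRI}), with $m\ge2$. Since ${\cal G}\ge0$
and $\cT[GJ]$ raises $\cN$ by four, Eq.~(\ref{POLY}) gives
\[
\|\psi_m\|\le C\av\cS_\psi^{1/2}+C_m\|\psi_{m-4}\|,
\]
with $C_m$ independent of $K$. If $\psi_0=0$, induction gives
$\|\psi_m\|^2\le C'_m\av\cS_\psi$ for every $m$. Hence
\[
\|\psi\|^2\le\sum_{m\le m_0}\|\psi_m\|^2+\frac{\av\cN_\psi}{m_0}
\le C''_{m_0}\av\cS_\psi+\frac C{m_0}\|\psi\|^2 .
\]
A large fixed $m_0$ completes the proof of Fact 3.

\section*{Appendix D}

In this appendix we prove Eq.~(\ref{DET}) and then Fact 4. Say that a symmetric
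matrix $M$ has \emph{size} $\kappa$ if it vanishes unless $q_\alpha+q_\beta=0$
and if
\[
|M_{\alpha\beta}|\le\frac{\kappa\,w_{q_\alpha}}
{2\sqrt{\lambda_\alpha\lambda_\beta}}
\le\frac{\kappa\,w_{q_\alpha}}4
\Big(\frac1{\lambda_\alpha}+\frac1{\lambda_\beta}\Big).
\]
By Eq.~(\ref{RB}), $T$ and $T_\varphi$ have size one. More generally, a
symmetric product of $2j-1$ factors taken from $T,T_\varphi,\bar T_\varphi$ has
size $\theta^{2j-2}$, as one sees by splitting off $R^{1/2}$ at both ends.

Regard $M_{ph,p'h'}$ as a tensor with four indices. Its $\ell^2$ norm is at
most $C\kappa$. Any division of the indices into two nonempty groups makes it a
matrix. \emph{For every division other than $ph\,|\,p'h'$, this matrix has
operator norm at most $C\kappa K^{-1/2}$.} Indeed, if one index is set against
three, the rows are orthogonal by momentum conservation. Each has squared norm
at most $\kappa^2\sum_\beta w_{q_\beta}^2/\lambda_\beta\le C\kappa^2/K$. For
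$ph'\,|\,p'h$ and $pp'\,|\,hh'$, the absolute row and column sums are at most
$\kappa\sup\eta\le C\kappa/K$, and Schur's test applies. We also note that, if
$S$ has size one,
\begin{equation}
\sum|M_{ph,p'h'}S_{ph',p'h}|\le\kappa\sum_{p,h,h'}
\frac{w_{p-h}w_{p-h'}}{\lambda_{ph}\lambda_{ph'}}
=\kappa\sum_p\eta(p)^2\lesssim\kappa K^{-1}.
\label{EXCH}
\end{equation}
The first step uses the inequality of the arithmetic and geometric means and
the symmetry $p\leftrightarrow p'$.

Let $S$ be $T$ or $T_\varphi$. Put $\Phi^S_n=\cT[S]^n\Omega/n!$, and
$\Phi_n^S=0$ for $n<0$. We claim that
\begin{equation}
\cT[M]^\dagger\Phi_n^S=\tfrac12\tr(\bar MS)\,\Phi^S_{n-1}
+\cT[S\bar MS]\,\Phi^S_{n-2}+\sum_{i=1}^4P_i\Phi^S_{n-i},
\qquad\|P_i\|_2\lesssim\kappa K^{-1/2},
\label{LOWER}
\end{equation}
where $P_i$ is a creation polynomial of degree $4(i-1)$.

The four annihilators in $\cT[M]^\dagger$ act as derivatives. They produce a
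bounded number of terms $P\Phi^S_{n-i}$, in which the indices of $\bar M$ are
contracted with indices of $i$ copies of $S$, at least one on each copy.
Consider first the terms in which each pair of $M$ is contracted as a whole
with a pair of $S$. They are the same as for bosons and give the first two
terms of Eq.~(\ref{LOWER}). The other terms with $i=1$ are bounded by
Eq.~(\ref{EXCH}). For $i\ge2$, contract the copies one at a time. Each step
multiplies the $\ell^2$ norm by at most the operator norm of $S$, divided into
contracted and free indices. We gain a factor $K^{-1/2}$ unless every copy is
divided as $ph\,|\,p'h'$. In that last case $i=2$, and the term is either
bosonic or has $M$ divided as $ph'\,|\,p'h$ between the two copies. Its norm is
then at most $C\kappa K^{-1/2}\|S\|\,\|S\|_{HS}$. This proves the claim.

Let $\Phi'_n=\Phi_n^{T_\varphi}={\cal U}_\varphi\Phi_n$ and
$Z_n=\av{\Phi_n,\Phi'_n}$. Start from $nZ_n=\av{\cT[T]\Phi_{n-1},\Phi_n'}$ and
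apply Eq.~(\ref{LOWER}) to the vector on the right. Move the resulting operator
$\cT[T_\varphi TT_\varphi]$ to the left, apply Eq.~(\ref{LOWER}) there, and
continue alternately. At step $j$ the matrix has size $\theta^{2j-2}$ and the
scalar term is $\frac12\tr(TT_\varphi)^jZ_{n-j}$. For $n\le n_0$ the powers of
$\cN$ in Eq.~(\ref{POLY}) cost only powers of $\log K$. Thus
\begin{equation}
nZ_n=\sum_{j=1}^n\Big[\tfrac12\tr(TT_\varphi)^j\,Z_{n-j}+r_{nj}\Big],\qquad
|r_{nj}|\le\gamma\,\theta^{2j}\max_{0\le i\le3}\|\Phi_{n-j-i}\|^2,
\label{REC}
\end{equation}
where $\gamma\lesssim K^{-1/2}$. Moreover
$|\tr(TT_\varphi)^j|\le C\theta^{2j}$.

Take first $\varphi=0$ and put $u_n=\max_{m\le n}\theta^{-m}\|\Phi_m\|^2$.
Equation (\ref{REC}) gives $u_n\le\max(1,C/n)\,u_{n-1}$, and therefore
\begin{equation}
\|\Phi_n\|^2\le C\theta^n\qquad(n\le n_0).
\label{DECAY}
\end{equation}
In particular $1\le\|\Phi\|\le C$. The Taylor coefficients $Z_n^B$ in $s$ of
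$\det(1-sTT_\varphi)^{-1/2}$ obey Eq.~(\ref{REC}) with $r_{nj}=0$, so that also
$|Z_n^B|\le C\theta^n$. For $\Delta_n=\theta^{-n}|Z_n-Z_n^B|$, subtraction
gives
\[
\Delta_0=0,\qquad\Delta_n\le\frac Cn\Big(\gamma+\max_{m<n}\Delta_m\Big).
\]
Hence $\Delta_n\le C\gamma$. Summing over $n\le n_0$ proves Eq.~(\ref{DET}),
since $\theta^{n_0}$ is smaller than any power of $1/K$.

We now turn to the rest of Fact 4. Put
$B_\alpha=\sum_\beta T_{\alpha\beta}A_\beta^\dagger$. Then
$a_x\Phi_n=\tau_x\Phi_{n-1}$, where $\tau_p=\sum_ha_h^\dagger B_{ph}$ and
$\tau_h=-\sum_pa_p^\dagger B_{ph}$. By Eq.~(\ref{POLY}),
\[
\av{H_0}_\Phi\lesssim\sum_{\alpha,\beta}\lambda_\alpha T_{\alpha\beta}^2
\le CK\sum_qw_q^2|L_q|\lesssim K .
\]
As $\cN\le4n_0$ on $\Phi$, this proves $\av\cM_\Phi\lesssim1$. It remains to
estimate the three kinds of squares in $\cS$. We split
$d_x=d_x^++d_x^-+d_x^0$ according to whether the term in $Y_\alpha$ contains
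$A^\dagger$, $A$ or $D$. Below, $y$ is opposite to $x$, $\alpha$ is the pair
formed by $x$ and $y$, and $q=q_\alpha$.

\medskip
(a) \emph{The squares $|a_x+d_x|^2$.} We have exactly
$D_q\Phi_n=[D_q,\cT[T]]\Phi_{n-1}$ and
\[
A_{ph}\Phi_n=B_{ph}\Phi_{n-1}
-\sum_{p',h'}T_{ph',p'h}A^\dagger_{p'h'}\Phi_{n-1}-\tau_p\tau_h\Phi_{n-2}.
\]
The bosonic terms cancel because $T+GT+GJ=0$, and we are left with
\begin{equation}
(a_x+d_x^-+d_x^0)\Phi_n+d_x^+\Phi_{n-1}=\pm\sum_ya_y^\dagger
\big(P_\alpha^1\Phi_{n-1}+P_\alpha^2\Phi_{n-2}+P_\alpha^3\Phi_{n-1}\big),
\label{RES}
\end{equation}
where
\[
P_\alpha^1=-\sum G_{\alpha,ph}T_{ph',p'h}A^\dagger_{p'h'},\qquad
P_\alpha^2=-\sum G_{\alpha,ph}\tau_p\tau_h,\qquad
P_\alpha^3=z_\alpha[D_q,\cT[T]].
\]
Each of these satisfies $\|P^i_\alpha\|_2\le Cw_q/\lambda_\alpha$. For $P^1$,
the coefficient of $A^\dagger_{p'h'}$ vanishes unless $(p',h')\in L_{-q}$ and
is at most $(w_q/\lambda_\alpha)[\eta(p')+\eta(h')]$, so that Eq.~(\ref{LAT})
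applies. For $P^2$ we use
$\sum_{(p,h)\in L_q}\|\tau_p\|_2\|\tau_h\|_2\le\|T\|_{HS}^2$. For $P^3$ we use
Eq.~(\ref{ZB}) and the fact that $D_q$ shifts one index at a time.

Summing Eq.~(\ref{RES}) over $n\le n_0$ gives $(a_x+d_x)\Phi$, except for the
term $d_x^+\Phi_{n_0}$. By Eqs.~(\ref{POLY}), (\ref{LUNE}) and (\ref{DECAY}),
\[
\sum_xe_x\|(a_x+d_x)\Phi\|^2\lesssim
\sum_\alpha\frac{w_{q_\alpha}^2}{\lambda_\alpha}
+\theta^{n_0}\tr G\lambda G\lesssim K^{-1}.
\]

\medskip
(b) \emph{The squares $|d_x^\dagger|^2$.} Here
$(d_x^-)^\dagger=\pm\sum_{y,\beta}G_{\alpha\beta}A_\beta^\dagger a_y$ and
$(d_x^+)^\dagger=\pm\sum_{y,\beta}G_{\alpha\beta}A_{\bar\beta}a_y$. Given
$\beta$, each of $x$ and $y$ determines the other. Also
$e_xG_{\alpha\beta}^2\le w_{q_\beta}^2/\lambda_\beta$, whose sum over $\beta$
is at most $C/K$. We use
$\sum_\beta\|A_\beta\psi\|^2\le\|\cN\psi\|^2$, together with its adjoint form
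$\|\sum_\beta A_\beta^\dagger\psi^\beta\|^2\le
\sum_\beta\|(\cN+2)\psi^\beta\|^2$. They give
\[
\sum_xe_x\|(d_x^\pm)^\dagger\Phi\|^2\le
\frac CK\sum_y\|(\cN+2)a_y\Phi\|^2\lesssim K^{-1}.
\]
For the remaining part,
$e_x^{1/2}\|(d_x^0)^\dagger\Phi\|\le\sum_{|x-y|\le Q}w_{x-y}\|\cN a_y\Phi\|$.
Since $\sum_{|q|\le Q}w_q\le CQ/K$, Young's inequality gives
$\sum_xe_x\|(d_x^0)^\dagger\Phi\|^2\lesssim(Q/K)^2$.

\medskip
(c) \emph{The squares $|D_q|^2$.} They contribute at most
$C(Q/K)\|\cN\Phi\|^2\lesssim K^{-1/3}$.

\medskip\noindent
Together (a), (b) and (c) give $\av\cS_\Phi\lesssim K^{-1/3}$, which completes
the proof of Fact 4.

\begin{thebibliography}{99}
\bibitem{Sawada} K. Sawada, Phys. Rev. {\bf106}, 372 (1957).
\bibitem{Chang} G. S. Setlur and Y.-C. Chang, Phys. Rev. B {\bf57}, 15144
(1998).
\bibitem{SC} G. S. Setlur and D. S. Citrin, \emph{Calculus of sea-displacement
operators}, arXiv:cond-mat/0110224.
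\bibitem{KJS} A. Kushwaha, R. P. Joshi and G. S. Setlur, \emph{Fermion as a
non-local particle-hole excitation}, arXiv:2501.06489.
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and
R. Seiringer, Commun. Math. Phys. {\bf374}, 2097 (2020); Invent. Math.
{\bf225}, 885 (2021).
\bibitem{BPSS} N. Benedikter, M. Porta, B. Schlein and R. Seiringer, Arch.
Ration. Mech. Anal. {\bf247}, 65 (2023).
\bibitem{CHN1} M. R. Christiansen, C. Hainzl and P. T. Nam, Forum Math. Pi
{\bf11}, e32 (2023); arXiv:2106.11161.
\bibitem{CHN2} M. R. Christiansen, C. Hainzl and P. T. Nam, Commun. Math. Phys.
{\bf401}, 1469 (2023).
\bibitem{CHN3} M. R. Christiansen, C. Hainzl and P. T. Nam, \emph{The
correlation energy of the electron gas in the mean-field regime},
arXiv:2405.01386.
\bibitem{BL} N. Benedikter and S. Lill, \emph{Momentum distribution of a Fermi
gas in the random phase approximation}, arXiv:2310.02706.
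\bibitem{BLN} N. Benedikter, S. Lill and D. Naidu, \emph{Momentum distribution
of a Fermi gas with Coulomb interaction in the random phase approximation},
arXiv:2511.03654.
\bibitem{OY} D. H. Ou Yang, \emph{Collective behaviors of an electron gas in
the mean-field regime}, arXiv:2512.24666.
\bibitem{GMB} M. Gell-Mann and K. A. Brueckner, Phys. Rev. {\bf106}, 364
(1957).
\bibitem{Erdahl} R. M. Erdahl, Int. J. Quantum Chem. {\bf13}, 697 (1978).
\bibitem{Hastings} M. B. Hastings, \emph{Perturbation theory and the sum of
squares}, arXiv:2205.12325.
\bibitem{DYN} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer,
Ann. Henri Poincar\'e {\bf23}, 1725 (2022).
\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Comm. Pure
Appl. Math. {\bf68}, 413 (2015).
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta and B. Schlein, \emph{Upper
bound on the correlation energy of a dense Fermi gas in the thermodynamic
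limit}, arXiv:2610.25262.
\bibitem{TL} \emph{The Gell-Mann--Brueckner formula through constant order for
Coulomb jellium in the thermodynamic limit}, arXiv:2612.34140.
\bibitem{Anderson} P. W. Anderson, Phys. Rev. Lett. {\bf18}, 1049 (1967);
Phys. Rev. {\bf164}, 352 (1967).
\bibitem{vdC} J. G. van der Corput, Math. Ann. {\bf81}, 1 (1920).
\bibitem{Jarnik} V. Jarn\'{\i}k, Math. Z. {\bf24}, 500 (1926).
\end{thebibliography}

\end{document}
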